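\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\title{The Deligne-Simpson problem with prescribed\\ residues and monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{tm}{Theorem}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{defi}[tm]{Definition}
\newtheorem{rem}[tm]{Remark}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\HH}{{\bf H}}
\newcommand{\OO}{{\cal O}}
\newcommand{\XX}{{\cal X}}
\newcommand{\YY}{{\cal Y}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\begin{document}
\maketitle

\begin{abstract}
We study the {\em simultaneous Deligne-Simpson problem}: {\em for which
conjugacy classes $c_j\subset gl(n,\C)$ and $C_j\subset GL(n,\C)$ is there a
Fuchsian system on the Riemann sphere with residues in $c_j$ and monodromy
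operators in $C_j$?} A classical necessary condition is semistability: the
exponents have sum $0$, and have a non-positive sum on every subspace invariant
under the monodromy.

We prove that every semistable datum can be deformed, with all the classes
$c_j$ and $C_j$ fixed, into a Fuchsian system. There is no restriction on
eigenvalues, Jordan forms, resonances or reducibility. More generally, we find
the partial indices of the Riemann-Hilbert problem with prescribed exponents at
a general point of every irreducible component of the space of monodromy data.
For irreducible monodromy we obtain a numerical criterion.
\end{abstract}
\tableofcontents

\section{Introduction}

Fix a set $S=\{a_1,\ldots,a_{p+1}\}\subset\C$ and consider a Fuchsian system
of size $n$
\begin{equation}\label{Fuchs}
{\rm d}X/{\rm d}t=\Big(\sum_{j=1}^{p+1}A_j/(t-a_j)\Big)X,\qquad
A_1+\ldots+A_{p+1}=0 .
\end{equation}
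Its monodromy operators along a standard system of loops satisfy
\begin{equation}\label{prod}
M_1\ldots M_{p+1}=I .
\end{equation}
Thus each pole carries two conjugacy classes. The {\em Deligne-Simpson problem
(DSP)} prescribes one of them and asks for an irreducible tuple of matrices
$A_j$ or $M_j$. The {\em simultaneous DSP} prescribes both:

{\em For which classes $c_j\subset gl(n,\C)$ and $C_j\subset GL(n,\C)$ is there
a system (\ref{Fuchs}) with $A_j\in c_j$ and $M_j\in C_j$ for all $j$?}

The two separate problems have been solved. After the work of Simpson
\cite{Si}, Katz \cite{Ka} and Kostov \cite{Ko2,Ko3}, the additive one was
settled by Crawley-Boevey \cite{CB1}. The multiplicative one was settled by
Crawley-Boevey and Shaw \cite{CBS} (sufficiency) and by Crawley-Boevey and
Hubery \cite{CBH} and Shu \cite{Sh1} (necessity); see also \cite{He,Sh2}, and
\cite{Os} for scalar equations. These results do not decide the simultaneous
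problem. At a {\em resonant} pole, where two eigenvalues of $A_j$ differ by a
non-zero integer, the Jordan form of $M_j$ is not determined by $c_j$. It
depends on all the residues and on the positions of the poles.

If one starts from the operators $M_j$, one meets the Riemann-Hilbert problem
with prescribed exponents. A monodromy group and a choice of exponents give a
vector bundle with a logarithmic connection, and one needs this bundle to be
trivial. If it is trivial, then the exponents of every invariant subspace have
a non-positive sum \cite{Bo1}. This condition, semistability, is used in
Bolibruch's counterexamples to Hilbert's 21st problem and in Kostov's
non-existence theorem for zero index of rigidity \cite{Ko2}. For an individual
monodromy group it is not sufficient. The classical positive results, such as
the theorem of Bolibruch and Kostov on irreducible groups \cite{Bo2,Ko1} and
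its extensions \cite{GS,EsH,BMM}, keep the monodromy and change the exponents.

We keep the exponents and let the monodromy move within its conjugacy classes.
We show that semistability is then the only obstruction
(Theorem~\ref{main}). In particular, solvability of the simultaneous DSP does
not depend on the positions of the poles. This follows from a formula for the
splitting type of the bundle at a general point of any component of the space
of monodromy data (Theorem~\ref{indices}). Components consisting of reducible
groups are included. Already the simplest of them, $M_j=I$, contains the
saturation theorem of Knutson and Tao (Remark~\ref{KTrem}).

\section{Definitions and known facts}

\subsection{The quantities $d$, $\nu$, $g$ and $\gamma$}

For a square matrix of size $n$ let $k_i(\sigma)$ be the number of its Jordan
blocks with eigenvalue $\sigma$ and of size $\geq i$. Set
$\nu=\sum_{\sigma,i}\binom{k_i(\sigma)}{2}$. The centralizer has dimension
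$\sum k_i(\sigma)^2$, so the dimension of the conjugacy class $C$ of the matrix
is
\begin{equation}\label{dnu}
d(C)=n^2-n-2\nu(C).
\end{equation}

A {\em representation} is a vector space $V$ with operators $M_j$ satisfying
(\ref{prod}). We denote by $\XX(C)\subset C_1\times\ldots\times C_{p+1}$ the
variety defined by (\ref{prod}). If $U$ is an irreducible representation of
dimension $n$ with classes $C_j$, its index of rigidity is
$\kappa=2n^2-\sum d(C_j)$, and we set
$$g(U)=1-\kappa/2=1-n^2+\tfrac12\sum d(C_j)\geq 0 .$$

\begin{defi}
{\em Let $\Sigma$ be a finite set of isomorphism classes of irreducible
representations. Then $\gamma_\Sigma(V)$ is the sum of the numbers $g(U)$ over
the isomorphism classes $U\notin\Sigma$ of composition factors of $V$, each
class being counted {\em once}. We write $\gamma$ for $\gamma_\emptyset$.}
\end{defi}

We recall the solution of the multiplicative DSP. It serves only to make
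Corollary~\ref{irr} numerical. Let $\xi_{j,1},\ldots,\xi_{j,w_j}$ be the roots
of the minimal polynomial of $C_j$. Take the star-shaped graph with centre $0$
and arms $(j,1),\ldots,(j,w_j-1)$. Set $\alpha_0=n$ and
$\alpha_{j,i}={\rm rk}\,(M_j-\xi_{j,1})\ldots(M_j-\xi_{j,i})$. For an integer
vector $\beta$ on the vertices, with $\beta_{j,0}=\beta_0$ and
$\beta_{j,w_j}=0$, set
$$\xi^{[\beta]}=\prod_{j,i}\xi_{j,i}^{\beta_{j,i-1}-\beta_{j,i}},\qquad
g(\beta)=1-\sum_v\beta_v^2+\sum_{{\rm edges}\ uv}\beta_u\beta_v .$$

\begin{tm}[\cite{CBS,CBH,Sh1}]\label{DSP}
The variety $\XX(C)$ contains an irreducible representation if and only if
$\alpha$ is a positive root, $\xi^{[\alpha]}=1$, and $g(\alpha)>\sum g(\beta_i)$
whenever $\alpha$ is a sum of two or more positive roots $\beta_i$ with
$\xi^{[\beta_i]}=1$.
\end{tm}

\subsection{Invariant filtrations of a nilpotent operator}

Let $N$ be a nilpotent operator on a space $W$. We write $\nu(W)$ for $\nu(N)$,
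and similarly for subquotients. An {\em $N$-chain of type} $(m_1,\ldots,m_r)$
is a sequence $W=H_0\supset\ldots\supset H_r$ with $NH_{i-1}\subset H_i$ and
$\dim H_{i-1}/H_i=m_i$. By a theorem of Spaltenstein (\cite{Sp};
\cite[Corollary 2.8]{BO}), if $\sum m_i=\dim W$, then these chains form a
variety which is empty or of pure dimension $\nu(W)-\sum\binom{m_i}{2}$.

\begin{lm}\label{spal}
The $N$-invariant filtrations of $W$ whose successive quotients
$W_1,\ldots,W_r$ have given Jordan types form a variety which is empty or of
pure dimension $\nu(W)-\sum\nu(W_i)$. It is non-empty if and only if the Schur
function of the Jordan type of $W$ occurs in the product of those of the $W_i$.
\end{lm}

Indeed, refine the filtration by the images of the powers of $N$ in each
quotient. This identifies our variety with an open subset of a variety of
$N$-chains, which gives the first statement. The second is the theorem of Green
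and Klein, see \cite{Kl,Fu}.~~$\Box$

\subsection{Levelt filtrations; semistability}

A {\em logarithmic connection} is a vector bundle $E$ on $\C P^1$ with a
connection which near each pole $a$ has the form
$\nabla={\rm d}-A(t)\,{\rm d}t/(t-a)$, with $A$ holomorphic. We call $A(a)$ the
{\em residue} and its eigenvalues the {\em exponents}. With this sign, $\deg E$
is the sum of all exponents. Systems (\ref{Fuchs}) are the logarithmic
connections on the trivial bundle with poles in $S$. We write
$\chi(E)=\deg E+{\rm rk}\,E$.

\begin{defi}
{\em A {\em Levelt filtration} for $M\in GL(V)$ is a family of $M$-invariant
subspaces $V^\lambda$, $\lambda\in\C$, such that
$V^{\lambda+1}\subset V^\lambda$ and, for large integers $k$, one has
$V^{\lambda+k}=0$ while $V^{\lambda-k}$ is the generalized eigenspace of $M$
for $e^{2\pi i\lambda}$. Let $e^{2\pi iN}$, with $N$ nilpotent, be the
unipotent part of $M$. The {\em residue class} of the filtration is the
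conjugacy class of the operator $\bigoplus_\lambda(\lambda+N)$ on
$\bigoplus_\lambda V^\lambda/V^{\lambda+1}$.

We denote by $\YY=\YY(c,C)$ the algebraic variety of the data
$y=(V,(V_j^\lambda))$, where $V\in\XX(C)$ and $(V_j^\lambda)$ is a Levelt
filtration for $M_j$ with residue class $c_j$.}
\end{defi}

The following dictionary is classical \cite{Le,De,AB,GS}. Let $z=t-a_j$ and
$\theta=\nabla_{z\,{\rm d}/{\rm d}z}$. In a germ of a regular singular
connection, the $\theta$-stable lattices correspond bijectively to the Levelt
filtrations of the solution space. The lattice is generated by the
single-valued sections $z^{-\lambda-N}v$, $v\in V^\lambda$. Consequently, the
points $y\in\YY$ correspond to logarithmic connections $E_y$ with residues in
$c_j$, monodromy in $C_j$ and a basis of the fibre at the base point. The
correspondence respects holomorphic families. The invariant subbundles of $E_y$
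correspond to the subrepresentations $W\subset V$, and have degree
\begin{equation}\label{deg}
\deg W=\sum_{j,\lambda}\lambda\,
\dim\big((W\cap V_j^\lambda)/(W\cap V_j^{\lambda+1})\big).
\end{equation}
Note that $E_y$ depends on the positions of the poles, whereas $\YY$ does not.

\begin{defi}
{\em A point $y\in\YY$ is {\em semistable} if $\deg V=0$ and $\deg W\leq0$ for
all subrepresentations $W$. It is {\em stable} if moreover $\deg W<0$ for
$W\neq0,V$.}
\end{defi}

Both conditions are Zariski open, because Grassmannians are complete and
(\ref{deg}) is upper semicontinuous in the pair $(y,W)$. For any $y$, the upper
boundary of the convex hull of the points $(\dim W,\deg W)$ is the
{\em Harder-Narasimhan polygon} of $y$. We denote its successive sides by
$(n_1,e_1),\ldots,(n_s,e_s)\in\Z^2$.

\subsection{Parabolic connections\protect\label{parab}}

Let $T\subset\C P^1$ be finite, and fix numbers
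$\zeta_{a,1},\ldots,\zeta_{a,w}$ for each $a\in T$. A {\em parabolic connection
of type} $(\zeta,m)$ is a logarithmic connection $E$ with poles in $T$ and
residues $A_a$, together with flags
$E_a=F_{a,0}\supset\ldots\supset F_{a,w}=0$ such that
$$(A_a-\zeta_{a,i})F_{a,i-1}\subset F_{a,i},\qquad
\dim F_{a,i-1}/F_{a,i}=m_{a,i}\geq0 .$$
Invariant subbundles and their quotients inherit such flags. For $E$ of rank
$n$ set
$$\eta(E)=\sum_{a\in T}\Big(\binom n2-\sum_i\binom{m_{a,i}}2\Big)-n^2 .$$

Every logarithmic connection has {\em canonical flags}. Take for $\zeta_{a,i}$
the roots of the minimal polynomial of $A_a$, and for $F_{a,i}$ the image of
$(A_a-\zeta_{a,1})\ldots(A_a-\zeta_{a,i})$. The $m_{a,i}$ are then the numbers
$k_i(\sigma)$ of $A_a$. If $c_a$ is the class of $A_a$, it follows from
(\ref{dnu}) that
\begin{equation}\label{etacan}
\eta(E)=\tfrac12\sum d(c_a)-n^2 .
\end{equation}
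The {\em canonical model} of a representation is the logarithmic connection
with this monodromy whose exponents have real part in $[0,1)$, with its
canonical flags.

We use the standard deformation theory, see \cite{In,CB3}. Let $E_1,E_2$ have
the same $\zeta$, and let $K$ be the canonical bundle. Let ${\cal C}^0$ be the
sheaf of maps $E_1\to E_2$ preserving the flags. Let ${\cal C}^1$ be the sheaf
of maps $E_1\to E_2\otimes K(T)$ whose residues send $F_{a,i-1}$ to $F_{a,i}$.
Write $\HH^i(E_1,E_2)$ for the hypercohomology of
$\nabla:{\cal C}^0\to{\cal C}^1$. Then $\HH^0$ is the space of morphisms, and
$\HH^1$ classifies the extensions of $E_1$ by $E_2$ (for $E_1=E_2$, the first
order deformations). By Serre duality $\HH^i(E_1,E_2)$ is dual to
$\HH^{2-i}(E_2,E_1)$, and the Riemann-Roch formula gives
\begin{equation}\label{RR}
\begin{split}
&\dim\HH^1(E_1,E_2)-\dim\HH^0(E_1,E_2)\\
&\qquad=\eta(E_1\oplus E_2)-\eta(E_1)-\eta(E_2)+\dim\HH^0(E_2,E_1).
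\end{split}
\end{equation}
In particular, if $E$ is the canonical model of an irreducible representation
$U$, then $\HH^1(E,E)$ is a symplectic space of dimension $2+2\eta(E)=2g(U)$.

{\bf Convention.} The parabolic connections of a given type form an algebraic
stack locally of finite type. So do the pairs $(E,\varphi)$ with
$\varphi\in H^0(E)$; here $\varphi$ is any holomorphic section, not necessarily
horizontal. Dimensions of sets of such objects are taken in these stacks, i.e.
one subtracts the dimension of the automorphism group from the number of
parameters. All our sets are countable unions of constructible sets, so the
theorem on the dimension of fibres applies to them.

To justify the last sentence, consider a family of finite type. Degrees of
invariant subbundles are sums of exponents, so they take finitely many values.
Hence these subbundles, and composition series, are parametrized by schemes of
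finite type. An isomorphism of monodromy representations is a horizontal
rational map whose pole orders are bounded by differences of exponents. Hence
the existence of such an isomorphism is a constructible condition.

\section{The basic result}

\subsection{The simultaneous problem}

The poles $a_j$ and the classes $c_j$, $C_j$ are arbitrary throughout.

\begin{tm}\label{main}
1) There is a system (\ref{Fuchs}) with $A_j\in c_j$ and $M_j\in C_j$ if and
only if $\YY(c,C)$ has a semistable point. All semistable points outside a
nowhere dense closed analytic subset come from such systems.

2) There is such a system with an irreducible tuple $(A_j)$ if and only if
$\YY(c,C)$ has a stable point.
\end{tm}

The exceptional subset cannot be omitted. For example, an irreducible Heun
equation defines a logarithmic connection on $\OO\oplus\OO(-2)$. After a twist
by $\OO(1)$ it is stable, but its bundle is not trivial.

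The corollaries below are proved in Section~\ref{prcor}.

\begin{cor}\label{irr}
There is a system (\ref{Fuchs}) with $A_j\in c_j$, $M_j\in C_j$ and irreducible
monodromy if and only if

1) $\sum\tr c_j=0$;

2) for all $j$ and $\sigma\in\C^*$, the Schur function of the Jordan type of
$C_j$ at $\sigma$ occurs in the product of the Schur functions of the Jordan
types of $c_j$ at the eigenvalues $\lambda$ with $e^{2\pi i\lambda}=\sigma$;

3) the classes $C_j$ satisfy the conditions of Theorem~\ref{DSP}.
\end{cor}

For diagonalizable monodromy operators one can prescribe the whole germ at each
pole.

\begin{cor}\label{germs}
Let the classes $C_j$ be diagonalizable and satisfy the conditions of
Theorem~\ref{DSP}. At each $a_j$ let a germ $\dot X=B_j(t)X$ be given, regular
singular, with a pole of any order and with monodromy in $C_j$. Suppose that
$\sum\Res_{a_j}\tr B_j=0$. Then there is a system on $\C P^1$ with irreducible
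monodromy and no singular point outside $S$ which is holomorphically gauge
equivalent to the given germ at every $a_j$.
\end{cor}

For reducible monodromy the exponents are subject to inequalities. Fix the
classes $C_j$ and, for each $j$ and each eigenvalue $\sigma$ of $C_j$, an
ordered list of Jordan types. An {\em admissible choice of exponents}
$\Lambda$ assigns to the members of each list numbers $\lambda$ with
$e^{2\pi i\lambda}=\sigma$ and with strictly increasing real parts. It defines
classes $c_j(\Lambda)$.

\begin{cor}\label{cones}
There is a finite union ${\cal K}$ of rational polyhedral cones, independent of
the poles, such that the simultaneous DSP is solvable for $c_j(\Lambda)$, $C_j$
if and only if ${\rm Re}\,\Lambda\in{\cal K}$. In particular, for unipotent
$C_j$ and an integer $k\geq1$, it is solvable for $k\Lambda$ if and only if it
is solvable for $\Lambda$.
\end{cor}

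The next statement answers Hilbert's 21st problem, with prescribed residue
classes, for a very general point of every component of $\XX(C)$.

\begin{cor}\label{RH}
Fix the poles and the classes $C_j$. For all $V$ outside a meagre subset of
$\XX(C)$ and for all classes $c_j$, the representation $V$ is the monodromy of
a system (\ref{Fuchs}) with $A_j\in c_j$ if and only if it underlies a
semistable point of $\YY(c,C)$.
\end{cor}

Finally, we return to the classes studied in \cite{Ko2}. There Kostov shows
that for multiples of diagonalizable classes with $\kappa=0$ and relatively
generic eigenvalues, every monodromy group is reducible. A single resonance is
nevertheless enough to make the residues irreducible.

\begin{cor}\label{kostov}
Let $C_j$ be the direct sum of $l>1$ copies of a diagonalizable class $C_j^0$,
where the classes $C_j^0$ admit an irreducible representation with
$\kappa\leq0$. Let $c_j$ be diagonalizable classes with $\exp(2\pi ic_j)=C_j$
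and $\sum\tr c_j=0$, at least one of them resonant. Then there is a system
(\ref{Fuchs}) with $M_j\in C_j$ and an irreducible tuple of residues
$A_j\in c_j$.
\end{cor}

\subsection{The result in the general case}

Denote by $B(n,e)$ the {\em balanced} bundle of rank $n$ and degree $e$, i.e.
the sum of $n$ line bundles whose degrees have sum $e$ and differ by at most 1.

\begin{tm}\label{indices}
For all $y$ outside a nowhere dense closed analytic subset of $\YY(c,C)$ there
is an isomorphism of vector bundles
$$E_y\cong B(n_1,e_1)\oplus\ldots\oplus B(n_s,e_s),$$
where the $(n_i,e_i)$ are the sides of the Harder-Narasimhan polygon of $y$.
\end{tm}

{\bf Proof of Theorem~\ref{main}:} A subbundle of a trivial bundle has degree
$\leq0$, with equality exactly when it is constant. So a system (\ref{Fuchs})
gives a semistable point, which is stable exactly when the $A_j$ have no common
proper non-zero invariant subspace. Conversely, the polygon of a semistable
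point has the single side $(n,0)$, and $B(n,0)$ is trivial. As the semistable
points and the stable points form open sets, Theorem~\ref{indices} gives both
statements.~~$\Box$

{\bf Plan of the proof of Theorem~\ref{indices}:} We compute $h^0(E_y)$ by
comparing two dimensions. Lemma~\ref{lower} bounds the dimension of each
component of $\YY$ from below. Proposition~\ref{upper} bounds from above the
dimension of the set of pairs $(E,\varphi)$, $\varphi\in H^0(E)$. The quantity
$\gamma$ appears in both bounds and cancels. The upper bound is proved by
induction, passing to the quotient by the subconnection generated by $\varphi$.
When $\varphi$ generates $E$ it defines a scalar Fuchsian equation; this case
is treated in Section~\ref{cyclicsec}.

Several ideas come from elsewhere. The induction is modelled on Schofield's
computation of generic Hom spaces \cite{Sc}, which also underlies the proofs of
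saturation in \cite{DW,Be}. Upper bounds involving a quantity like $\gamma$ are
due to Crawley-Boevey \cite{CB2,CBS}. The use of the Wronskian extends an
argument of Eisenbud and Harris \cite{EH}, which concerns trivial monodromy.
The isotropy of families of scalar equations is a version of the Lagrangian
property of opers, cf. \cite{Kaw}.

\section{Proof of Theorem \protect\ref{indices}}

\subsection{The proof itself}

For a logarithmic connection $E$ set
$$\chi^+(E)=\max\{\chi(F):F\subset E\ \mbox{an invariant subbundle}\}.$$
The subbundles $0$ and $E$ are allowed. Since $\chi(F)\leq h^0(F)\leq h^0(E)$,
\begin{equation}\label{easy}
\max(0,\chi(E))\leq\chi^+(E)\leq h^0(E).
\end{equation}
We write $\gamma_\Sigma(E)$ for the value of $\gamma_\Sigma$ on the monodromy
of $E$.

\begin{lm}\label{lower}
The local dimension of $\XX(C)$ at any point $V$ is at least
$\frac12\sum d(C_j)+\gamma(V)$.
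\end{lm}

\begin{prop}\label{upper}
Fix a type $(\zeta,m)$ of parabolic connections with poles in $S$, and let
$\eta$ be the corresponding value of $\eta(E)$. For every $\Sigma$ and every
integer $b$, the set of pairs $(E,\varphi)$, $\varphi\in H^0(E)$, with
$\gamma_\Sigma(E)+\chi^+(E)\leq b$ has dimension at most $\eta+b$.
\end{prop}

These two statements are proved in the next two subsections.

$1^0$. Let $\YY_0$ be an irreducible component of $\YY$. Choose a dense Zariski
open subset $\YY_1\subset\YY_0$ which is smooth, meets no other component, and
on which $\gamma$ and the Harder-Narasimhan polygon are constant. Then $\chi^+$
is constant on $\YY_1$ as well.

The map $\YY\to\XX(C)$ is the pull-back of a homogeneous fibre bundle over
$\prod C_j$. By Lemma~\ref{spal} and (\ref{dnu}), its fibre has pure dimension
$\sum(\nu(C_j)-\nu(c_j))=\frac12\sum(d(c_j)-d(C_j))$. Give each $E_y$ its
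canonical flags. Lemma~\ref{lower} and (\ref{etacan}) yield
\begin{equation}\label{lowY}
\dim\YY_1-n^2\geq\eta+\gamma .
\end{equation}

$2^0$. Let $r$ be the least value of $h^0(E_y)$ on $\YY_0$. It is attained
outside a proper closed analytic subset. Let ${\cal Z}$ be the set of all
parabolic connections of our type with $h^0\geq r$ and with the same values of
$\gamma$ and $\chi^+$ as on $\YY_1$. A point $y\in\YY_1$ is determined by
$E_y\in{\cal Z}$ and a basis of one fibre, so
$\dim\YY_1-n^2\leq\dim{\cal Z}$. Proposition~\ref{upper} gives
$$\dim{\cal Z}+r\leq\eta+\gamma+\chi^+ .$$
Comparing with (\ref{lowY}) we get $r\leq\chi^+$. By (\ref{easy}), $r=\chi^+$.

$3^0$. Twisting by $\OO(ka_1)$ adds $k$ to the exponents at $a_1$ and does not
change the variety $\YY$. So for each $k\in\Z$, outside a proper closed
analytic subset of $\YY_0$,
$$h^0(E_y(k))=\chi^+(E_y(k))=\sum_i\max\big(0,\,e_i+(k+1)n_i\big)
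=\sum_ih^0\big(B(n_i,e_i)(k)\big).$$
The middle equality holds because the maximum defining $\chi^+$ is attained at
a vertex of the polygon. Only finitely many $k$ need be considered: the
vanishing of $h^0$ persists when $k$ decreases, and that of $h^1$ persists when
$k$ increases. A bundle on $\C P^1$ is determined by the numbers $h^0$ of its
twists. This proves the theorem.~~$\Box$

\subsection{Proof of Lemma \protect\ref{lower}}

$1^0$. We use induction on $n$. Choose an irreducible subrepresentation
$U\subset V$ and define $V'\subset V$ as follows.

If $g(U)=0$, let $V'$ be the sum of all subrepresentations isomorphic to $U$.

If $g(U)>0$, let $V'$ be the largest subrepresentation all of whose composition
factors are isomorphic to $U$.

Let $q$ be the length of $V'$, let $n'=q\dim U$, and let $C_j'$ be the classes
of $V'$. Let $\XX'$ be the conjugation orbit of $V'$ in the first case, and
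$\XX(C')$ in the second. We claim that
\begin{equation}\label{piece}
\dim_{V'}\XX'\geq\tfrac12\sum d(C_j')+g(U).
\end{equation}
In the first case $V'\cong U^q$, and both sides equal $n'^2-q^2$. In the second
case $U^q$ lies in the closure of the orbit of $V'$. Hence
$$\tfrac12\sum d(C_j')\geq q^2\big((\dim U)^2+g(U)-1\big)\geq n'^2+g(U)-1 .$$
Since $\XX'$ is a fibre of a map $\prod C_j'\to SL(n',\C)$, its local dimension
is at least $\sum d(C_j')-n'^2+1$. This gives (\ref{piece}).

If $V'=V$ we are done. Otherwise let $V''=V/V'$ have dimension $n''$ and
classes $C_j''$, and set $\XX''=\XX(C'')$. Note that
$\gamma(V)\leq g(U)+\gamma(V'')$.

$2^0$. Let $G=GL(n,\C)$ and let $\Pi\subset G$ be the stabilizer of the
subspace $V'$. Let $Y_j$ be the variety of matrices in $C_j\cap\Pi$ whose
diagonal blocks lie in $C_j'$ and $C_j''$. Then $G\times_\Pi Y_j$ is the
variety of matrices in $C_j$ together with an invariant subspace of the
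prescribed kind. By Lemma~\ref{spal} it has pure dimension
$d(C_j)+\nu(C_j)-\nu(C_j')-\nu(C_j'')$. The map $Y_j\to C_j'\times C_j''$ is a
homogeneous fibre bundle under the block-diagonal subgroup. Using
$\dim G/\Pi=n'n''$ and (\ref{dnu}), we find that its fibre has pure dimension
$$f_j=\tfrac12\big(d(C_j)-d(C_j')-d(C_j'')\big).$$

$3^0$. Let $Z\subset\prod Y_j$ consist of the tuples with product $I$ whose
diagonal blocks form points of $\XX'$ and $\XX''$. It is cut out by $n'n''$
equations in the pull-back to $\XX'\times\XX''$ of the bundles from $2^0$.
Hence the local dimension of $G\times_\Pi Z$ at the point $(V,V')$ is at least
$$\dim_{V'}\XX'+\dim_{V''}\XX''+\sum f_j\geq
\tfrac12\sum d(C_j)+g(U)+\gamma(V''),$$
by (\ref{piece}) and the induction hypothesis.

It remains to see that this point is isolated in its fibre under the map
$G\times_\Pi Z\to\XX(C)$. In the first case $V'$ is the only subrepresentation
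isomorphic to $U^q$. In the second case $V''$ contains no copy of $U$. So
$\Hom(V',V'')=0$, and this is the tangent space at $V'$ to the variety of
subrepresentations of $V$.~~$\Box$

\subsection{Proof of Proposition \protect\ref{upper}}

We say that $\varphi$ {\em generates} $E$ if it lies in no proper invariant
subbundle. The following lemma is proved in Section~\ref{cyclicsec}.

\begin{lm}\label{cyclic}
For a fixed type, the set of pairs $(E,\varphi)$ such that $\varphi$ generates
$E$ and $\gamma_\Sigma(E)\leq b$ has dimension at most $\eta+\chi(E)+b$.
\end{lm}

Here $\chi(E)$ is determined by the type. We prove the proposition by induction
on the rank $n$, for all types, all $\Sigma$ and all $b$ at once. For $n=0$
there is nothing to prove.

$1^0$. Consider first the pairs with $\varphi\neq0$. Let $E'$ be the smallest
invariant subbundle containing $\varphi$, and let $E''=E/E'$, both with the
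induced flags. We may fix the types of $E'$ and $E''$, with values $\eta'$ and
$\eta''$, and also the number $b'=\gamma_\Sigma(E')$. By Lemma~\ref{cyclic},
the pairs $(E',\varphi)$ form a set of dimension at most
\begin{equation}\label{base}
\eta'+\chi(E')+b' .
\end{equation}

$2^0$. Fix such a pair $(E',\varphi)$; it has no non-trivial automorphisms. Let
$\Sigma'$ be the union of $\Sigma$ and the set of composition factors of the
monodromy of $E'$. Then $\gamma_\Sigma(E)=b'+\gamma_{\Sigma'}(E'')$. Taking
preimages of invariant subbundles of $E''$ we get
$\chi^+(E)\geq\chi(E')+\chi^+(E'')$. Hence
\begin{equation}\label{quot}
\gamma_{\Sigma'}(E'')+\chi^+(E'')\leq b'':=b-b'-\chi(E') .
\end{equation}

$3^0$. For fixed $E''$, the extensions $E$ form a stack of dimension
$\dim\HH^1(E'',E')-\dim\HH^0(E'',E')$. By (\ref{RR}) this equals
$\eta-\eta'-\eta''+\dim\HH^0(E',E'')$. As $\varphi$ generates $E'$, a morphism
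$E'\to E''$ is determined by the image of $\varphi$. Therefore
$$\dim\HH^0(E',E'')\leq h^0(E'').$$
So the set of pairs $(E,\varphi)$ lying over $(E',\varphi)$ has dimension at
most $\eta-\eta'-\eta''$ plus the dimension of the set of pairs
$(E'',\varphi'')$, $\varphi''\in H^0(E'')$, satisfying (\ref{quot}). By
induction the latter is at most $\eta''+b''$. Adding (\ref{base}), we obtain
the bound $\eta+b$ for the pairs with $\varphi\neq0$.

$4^0$. There remain the pairs with $\varphi=0$. Since $\chi^+\geq0$, it is
enough to show that a constructible set ${\cal Z}$ of finite type, consisting
of connections with $\gamma_\Sigma\leq b$, has dimension at most $\eta+b$.
Choose $k$ so large that $H^1(E(ka_1))=0$ and $\chi_k:=\chi(E(ka_1))>0$ for all
$E\in{\cal Z}$. By (\ref{easy}), $\chi^+(E(ka_1))=\chi_k$. The twist changes
neither $\eta$ nor $\gamma_\Sigma$. Applying $1^0$ -- $3^0$ to the non-zero
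sections of the bundles $E(ka_1)$, we get
$\dim{\cal Z}+\chi_k\leq\eta+b+\chi_k$.~~$\Box$

\section{The case of a generating section\protect\label{cyclicsec}}

\subsection{Proof of Lemma \protect\ref{cyclic}}

We need a local lemma and a global one. Their proofs occupy the rest of this
section.

\begin{lm}\label{local}
Let $\varphi$ be a cyclic vector of a germ of a regular singular connection of
rank $n$, and let $L$ be the lattice with basis
$\varphi,\theta\varphi,\ldots,\theta^{n-1}\varphi$. Consider the
$\theta$-stable lattices $E\supset L$ with $\dim E/L=\ell$, each together with
a flag of a given type $(\zeta_i,m_i)$ as in Subsection~\ref{parab}. They form
a variety of dimension at most $\ell-\sum_i\binom{m_i}2$.
\end{lm}

\begin{lm}\label{opers}
Let $T\supset S\cup\{\infty\}$ be finite. Consider the monic Fuchsian operators
$P$ of order $n$ with singular points in $T$, with exponents in a given
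countable set, and with trivial local monodromy at the points of
$T\setminus S$. Those whose monodromy satisfies $\gamma_\Sigma\leq b$ form a
set of dimension at most $b$.
\end{lm}

By the monodromy and the exponents of $P$ we mean those of the differential
module $D/DP$, where $D=\C(t)[{\rm d}/{\rm d}t]$.

Suppose that $\varphi$ generates $E$. Then $\varphi$ is a cyclic vector of the
module of rational sections of $E$. Let $P$ be its monic annihilator. If
$\vartheta$ is a local generator of the vector fields vanishing on $S$, the
expression
$\varphi\wedge\nabla_\vartheta\varphi\wedge\ldots\wedge
\nabla_\vartheta^{n-1}\varphi$ defines a non-zero section of
$\det E\otimes K(S)^{\binom n2}$, the {\em Wronskian}. Its order $\ell_j$ at
$a_j$ is the number $\ell$ of Lemma~\ref{local}. We may fix the numbers
$\ell_j$. Since $\deg K(S)=p-1$, the other zeros of the Wronskian form an
effective divisor $\Delta$ of degree
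$$\deg\Delta=\deg E+(p-1)\binom n2-\sum\ell_j .$$
The operator $P$ determines the module of rational sections and $\varphi$.
Hence it determines $E$ outside $S$, and also $\Delta$. We count dimensions
along the maps $(E,\varphi)\mapsto P\mapsto\Delta$.

The divisor $\Delta$ depends on at most $\deg\Delta$ parameters. For fixed
$\Delta$, the operator $P$ depends on at most $b$ parameters, by
Lemma~\ref{opers} with $T=S\cup{\rm supp}\,\Delta\cup\{\infty\}$. For fixed
$P$, the lattices and flags at the points $a_j$ depend on at most
$\sum\ell_j-\sum_{j,i}\binom{m_{j,i}}2$ parameters, by Lemma~\ref{local}. The
total is
$$\deg E+(p-1)\binom n2-\sum_{j,i}\binom{m_{j,i}}2+b
=\deg E+\eta+n^2-2\binom n2+b=\chi(E)+\eta+b .\quad\Box$$

\subsection{Proof of Lemma \protect\ref{local}}

$1^0$. {\em The $N$-chains $W=H_0\supset\ldots\supset H_r$ of type
$(m_1,\ldots,m_r)$ in which $H_r$ has a given Jordan type form a variety of
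dimension at most $\nu(W)-\nu(H_r)-\sum\binom{m_i}2$.}

Indeed, an invariant hyperplane $H\subset W$ is given by a line in the kernel
of $N$ on $W^*$. Suppose this line lies in $N^{i-1}W^*$ but not in $N^iW^*$.
Then passing from $W$ to $H$ lowers $k_i$ by 1 and keeps the other numbers
$k_{i'}$. Such lines depend on $k_i-1=\nu(W)-\nu(H)$ parameters. By induction
this proves the claim when all $m_i=1$. In general, the refinements of a chain
to a chain with steps of dimension 1 are all $N$-chains, and they form a
variety of dimension $\sum\binom{m_i}2$. The claim follows.

$2^0$. By Fuchs' criterion $L$ is $\theta$-stable. Let $(L^\lambda)$ and
$(V^\lambda)$ be the Levelt filtrations of $L$ and $E$. Then
$L^\lambda\subset V^\lambda$. Set
$$Q_\lambda=V^\lambda/L^\lambda,\qquad R_\lambda=V^\lambda/L^{\lambda+1},
\qquad\mbox{so that}\quad\ell=\sum_\lambda\dim Q_\lambda .$$
The fibre $L/zL$ is generated by $\varphi$ under $\theta$. So each
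$L^\lambda/L^{\lambda+1}$, which is the kernel of $R_\lambda\to Q_\lambda$, is
a cyclic $\C[N]$-module. The kernel of the surjection
$N^{i-1}R_\lambda\to N^{i-1}Q_\lambda$ is then cyclic too. As $k_i(W)$ is the
least number of generators of $N^{i-1}W$, we get
$k_i(R_\lambda)\leq k_i(Q_\lambda)+1$. Hence
\begin{equation}\label{cyc}
\nu(R_\lambda)\leq\nu(Q_\lambda)+\dim Q_\lambda .
\end{equation}

$3^0$. The flag is stable under the residue, so it splits along the generalized
eigenspaces $V^\lambda/V^{\lambda+1}$. It thus amounts to giving, for each
$\lambda$, an $N$-chain from $V^\lambda$ down to $V^{\lambda+1}$ whose steps
are the $m_i$ with $\zeta_i=\lambda$. All its terms contain $L^{\lambda+1}$, so
it is an $N$-chain from $R_\lambda$ down to $Q_{\lambda+1}$.

Fix the Jordan types of all $Q_\lambda$ and $R_\lambda$. In each class modulo
$\Z$ choose these chains successively, in the order of increasing
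${\rm Re}\,\lambda$. One starts where $V^\lambda$ is the whole generalized
eigenspace, and each chain determines $V^{\lambda+1}$. By $1^0$ and
(\ref{cyc}), the step $\lambda$ contributes at most
$$\nu(Q_\lambda)-\nu(Q_{\lambda+1})+\dim Q_\lambda
-\sum_{i:\,\zeta_i=\lambda}\binom{m_i}2$$
parameters. Since $Q_\lambda=0$ for almost all $\lambda$, the sum over
$\lambda$ is $\ell-\sum_i\binom{m_i}2$.~~$\Box$

\subsection{The two-form of a family}

Consider a holomorphic family $E$ of parabolic connections of fixed type with
poles in $T$, parametrized by a small ball ${\cal B}$. Cover $\C P^1$ by
$\C P^1\setminus T$ and by disjoint discs around the points $a\in T$. On these
sets choose frames depending holomorphically on the parameter, in which the
flags are constant. (All holomorphic bundles on the Stein manifold
$(\C P^1\setminus T)\times{\cal B}$ are trivial.)

Differentiating the connection matrices and the transition matrices along a
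tangent vector to ${\cal B}$ gives a cocycle $(u_0,u_a,f_a)$ of the complex of
Subsection~\ref{parab}, with $u_a-u_0=\nabla f_a$ on the punctured discs. Its
class in $\HH^1(E,E)$ is the {\em Kodaira-Spencer class}. The duality pairing
of two such classes is
\begin{equation}\label{omega}
\sum_{a\in T}\Res_a\tr\,(f_au_a'-f_a'u_0).
\end{equation}
This defines a two-form $\Omega(E)$ on ${\cal B}$, independent of the frames.

\begin{lm}\label{form}
1) If the bundle and the flags are constant, then $\Omega(E)=0$.

2) Suppose the family has a filtration by invariant subbundles whose successive
quotients $E_i$ have constant types. Then $\Omega(E)=\sum\Omega(E_i)$.

3) Suppose that two families $E$ and $\tilde E$, possibly of different types,
define the same family of meromorphic connections. Then
$\Omega(E)=\Omega(\tilde E)$.
\end{lm}

{\em Proof:} In 1) one can take $f_a=0$. In 2) choose frames adapted to the
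filtration as well as to the flags. The cocycles are then block triangular, and
(\ref{omega}) involves only their diagonal blocks.

For 3), regard a lattice with a flag at $a$ as a periodic chain of lattices. In
the chosen frame the chain of $E$ is constant. Locally on ${\cal B}$, the chain
of $\tilde E$ varies in the projective variety of chains with one period lying
between two fixed lattices. The stabilizer of the first chain acts on this
variety through an algebraic group. By the Bruhat decomposition it has finitely
many orbits. So, over a dense open subset of ${\cal B}$, the second chain stays
in a single orbit. Using a local section of the orbit map, we get a frame in
which both chains are constant. The two families then have the same cocycles on
the punctured discs, and (\ref{omega}) gives the same form. Equality on the
whole of ${\cal B}$ follows by continuity.~~$\Box$

\subsection{Proof of Lemma \protect\ref{opers}}

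The monic Fuchsian operators of order $n$ with singular points in $T$ form a
finite-dimensional affine space ${\cal A}$.

$1^0$. {\em Let $U_1,\ldots,U_r$ be irreducible differential modules over
$\C(t)$. There are at most countably many $P\in{\cal A}$ such that $D/DP$ has
these composition factors.}

After reordering the $U_i$, such an operator factors as $P=P_1\ldots P_r$,
where $P_i$ is the monic annihilator of a non-zero vector $\varphi_i\in U_i$.
The tuples $(\varphi_i)$ with $P_1\ldots P_r\in{\cal A}$ form countably many
algebraic families. If the claim fails, $P$ is non-constant on an irreducible
curve in one of them. Let $F$ be the function field of this curve. Write
$P=P^0+\sum x_kP^k$, where $P^0\in{\cal A}$, the $P^k\in D$ for $k\geq1$ are
linearly independent over $\C$, and $x_k\in F$. There is a place of $F$ at
which some $x_k$ has a pole.

Extend its valuation to $F(t)$ by the Gauss rule. The valuation ring ${\cal R}$
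has residue field $\C(t)$ and is stable under ${\rm d}/{\rm d}t$. Multiplying
$\varphi_i$ by an element of $F^*$ does not change $P_i$. So we may assume that
$\varphi_i\in U_i\otimes_{\C(t)}{\cal R}$ and that its reduction is non-zero.
As $U_i$ is irreducible, this reduction is a cyclic vector. Hence
$\varphi_i,\nabla\varphi_i,\ldots,\nabla^{\dim U_i-1}\varphi_i$ is a basis over
${\cal R}$, and $P_i$ has coefficients in ${\cal R}$. Then so does $P$. By the
linear independence of the $P^k$, this contradicts the pole of $x_k$.

$2^0$. Let ${\cal B}\subset{\cal A}$ be a smooth irreducible locally closed
subvariety consisting of operators as in the lemma. We must show that
$\dim{\cal B}\leq b$.

Let $e$ be the number of finite points of $T$, and set
$\vartheta=\prod_{a\in T\setminus\{\infty\}}(t-a)\cdot{\rm d}/{\rm d}t$. Let
$\varphi$ be the class of $1$ in $D/DP$. Define a bundle $J$ by the frame
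$\vartheta^i\varphi$, $0\leq i<n$, over $\C$, and by the frame
$t^{-i(e-1)}\vartheta^i\varphi$ near $\infty$. The bundle does not depend on
$P$. By Fuchs' criterion the connection on it is logarithmic.

In these frames only the last column of the connection matrix depends on $P$.
Each residue has non-zero entries on the subdiagonal and zeros below it. So its
last column is determined by the other columns and by its characteristic
polynomial. The exponents lie in a countable set, so they are constant on
${\cal B}$. Thus the residues are constant, and so are the canonical flags. By
1) of Lemma~\ref{form}, $\Omega(J)=0$.

$3^0$. Replace ${\cal B}$ by a small ball around a general point. Then $J$ has
a composition series depending holomorphically on the parameter. We may assume
that the following data are constant: the types of its factors, the conjugacy
classes of their monodromy operators, which factors have isomorphic monodromy,
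and which have monodromy in $\Sigma$.

Let $U_1,\ldots,U_r$ be the distinct families of irreducible representations
not in $\Sigma$ which occur, and let $q_i>0$ be their multiplicities. Let $G_i$
be the family of canonical models of $U_i$. For a factor in $\Sigma$ the family
of canonical models is constant, so its two-form is zero. By 2) and 3) of
Lemma~\ref{form},
$$0=\Omega(J)=\sum_{i=1}^rq_i\,\Omega(G_i).$$
So at each $x\in{\cal B}$ the image of the Kodaira-Spencer map
$$T_x{\cal B}\longrightarrow\bigoplus_{i=1}^r\HH^1(G_i,G_i)$$
is isotropic for a non-degenerate skew form. The target has dimension
$2\sum g(U_i)=2\gamma_\Sigma\leq2b$. Hence the map has rank at most $b$.

$4^0$. Shrink ${\cal B}$ so that this rank is constant. Suppose that the kernel
is non-zero, and take an integral curve of a non-vanishing holomorphic vector
field lying in it. Along this curve the first order deformations of all the
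$G_i$ are trivial. So the characters of the $U_i$ are constant, and hence so
are their isomorphism classes. A regular singular module is determined by its
monodromy, so we have uncountably many operators with the same composition
factors. This contradicts $1^0$. Therefore $\dim{\cal B}\leq b$.~~$\Box$

This completes the proofs of Theorems~\ref{indices} and \ref{main}.

\section{Proofs of the corollaries\protect\label{prcor}}

{\bf Proof of Corollary~\ref{irr}:} Condition 1) says that $\deg V=0$. By
Lemma~\ref{spal}, condition 2) says that a matrix in $C_j$ has a Levelt
filtration with residue class $c_j$. So the three conditions hold exactly when
$\YY$ has a point of degree $0$ with $V$ irreducible. These points are stable
and form an open set, so Theorem~\ref{main} applies.~~$\Box$

{\bf Proof of Corollary~\ref{germs}:} The $j$-th germ is a lattice $L_j$ in a
regular singular connection. As $C_j$ is diagonalizable, this connection is a
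direct sum of connections of rank 1, and the torus $(\C^*)^n$ acts on it by
automorphisms. The orbit of $L_j$ lies in a projective variety of lattices, so
its closure contains a fixed point $L_j^0$. The lattice $L_j^0$ is a direct sum
of lattices of rank 1. It is therefore logarithmic, with a diagonalizable
residue class $c_j$. It has the same determinant lattice as $L_j$, so
$\tr c_j=\Res_{a_j}\tr B_j$.

By Corollary~\ref{irr} there is a system (\ref{Fuchs}) with classes $c_j$,
$C_j$ and irreducible monodromy. The centralizer of a diagonalizable matrix
acts transitively on its Levelt filtrations with a given residue class. So the
germ of this system at $a_j$ is isomorphic to $L_j^0$. Replace each $L_j^0$ by
a nearby lattice from the orbit of $L_j$. The bundle remains trivial, because
triviality is an open condition.~~$\Box$

{\bf Proof of Corollary~\ref{cones}:} The variety $\YY$ is the same for all
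admissible $\Lambda$. To a subrepresentation $W$ attach the vector formed by
the dimensions in (\ref{deg}). The set of points $y$ having a subrepresentation
with a given vector is constructible. So on a dense open subset of each
component of $\YY$ the finite set of vectors which occur is constant.
Semistability is an open condition. Hence the component has a semistable point
if and only if $\deg V=0$ and (\ref{deg}) is non-positive for all these
vectors. Since (\ref{deg}) is an integer, these are homogeneous linear
conditions on ${\rm Re}\,\Lambda$ with integer coefficients. They define one
cone for each component. By Theorem~\ref{main} we can take for ${\cal K}$ the
union of these cones.~~$\Box$

The proof describes ${\cal K}$ through the subrepresentations of general points
of $\YY$. We do not give a closed list of its inequalities in the general
reducible case.

{\bf Proof of Corollary~\ref{RH}:} Only countably many tuples $(c_j)$ have
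$\YY(c,C)\neq\emptyset$, so we may fix one. Let $Z\subset\YY$ be the
exceptional set of Theorem~\ref{indices}. Locally over $\XX(C)$ the variety
$\YY$ is a product. For each $O$ from a countable base of non-empty open sets
of the fibre, the set of $V$ with $\{V\}\times O\subset Z$ is closed and has
empty interior. So for $V$ outside a meagre set, $Z$ is nowhere dense in the
fibre over $V$. The semistable points of this fibre form an open set. If it is
non-empty, it contains a point outside $Z$, which gives the required system.
The converse is part of the proof of Theorem~\ref{main}.~~$\Box$

{\bf Proof of Corollary~\ref{kostov}:} As $\kappa\leq0$, Lemma~\ref{lower}
shows that $\XX(C^0)$ has dimension greater than that of an orbit near an
irreducible point. So it contains infinitely many non-isomorphic irreducible
representations. Let $V$ be the direct sum of $l$ distinct ones. Its
subrepresentations are the finitely many partial sums. Choose the Levelt
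filtrations in general position with respect to all of them.

Let $W$ be a sum of $r$ summands, $0<r<l$. It contains the fraction $r/l$ of
each eigenspace of each $M_j$, and there it receives the exponents with the
smallest real parts. Thus $\deg W\leq(r/l)\deg V=0$. The inequality is strict,
because at least one eigenspace carries two different exponents. So the point
is stable, and part 2) of Theorem~\ref{main} applies.~~$\Box$

\begin{rem}\label{KTrem}
{\em The case $C_j=\{I\}$ recovers the saturation theorem of Knutson and Tao
\cite{KT}. Let $c_j$ be diagonalizable, with integer spectrum $\lambda_j$, and
let ${\bf V}(\lambda_j)$ be the irreducible $GL(n,\C)$-module with this highest
weight. Then $\YY$ is a product of flag varieties. Suppose that
$\bigotimes{\bf V}(k\lambda_j)$ has a non-zero invariant for some $k\geq1$. By
the Borel-Weil theorem and the Hilbert-Mumford criterion, $\YY$ has a
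semistable point. By Theorem~\ref{main}, $E_y$ is trivial for general $y$.

For large $r$, the space $H^0(E_y(-1))$ is the kernel of the map
$$V\otimes H^0\big(\OO(rS-\infty)\big)\longrightarrow
\bigoplus_j\bigoplus_{\lambda\leq r}V/V_j^\lambda$$
given by the Laurent coefficients at the poles. The two spaces have the same
dimension. The determinant of this map is therefore a non-zero invariant
section of the line bundle
$\bigotimes_{j,\lambda}\det(V_j^\lambda/V_j^{\lambda+1})^{-\lambda}$. By the
Borel-Weil theorem again, $\bigotimes{\bf V}(\lambda_j)$ has a non-zero
invariant. In this sense Corollary~\ref{cones} extends saturation from trivial
to arbitrary monodromy.}
\end{rem}

\end{document}
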